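\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{rmk}[teo]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\A}{{\cal A}}
\newcommand{\Ci}{{\cal C}}
\newcommand{\Ei}{{\cal E}}
\newcommand{\Si}{{\cal S}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title{Sharp Stability of Isoperimetric Inequalities for L\'evy Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the expected volume of a L\'evy sausage exceeds that of the sausage based on a ball of the same volume by at least a constant times the square of the Fraenkel asymmetry of its base. The same estimate holds for the exit problem. The result is valid at each fixed time, in every dimension $d\geq2$, for Brownian motion and for every isotropic L\'evy process with a strictly decreasing jump density. It sharpens inequalities of Peres and Sousi and of Drewitz, Sousi and Sun. As applications, we obtain the isocapacitary and Faber--Krahn inequalities for these processes with the optimal exponent $2$. For $\alpha$-stable processes, this gives the sharp quantitative form of the inequality for Riesz capacities and of the fractional Faber--Krahn inequality, which were known with exponent $6/\alpha$. For processes with jumps, the proof rests on reflections and uses neither compactness nor the regularity theory of free boundaries.

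\medskip\noindent
\emph{Keywords:} capacity, Faber--Krahn inequality, fractional Laplacian, L\'evy sausage, polarization, quantitative isoperimetric inequality.
\end{abstract}

\section{Introduction}

\subsection{Sausage and Exit Problems}

Consider a particle at rest in a Poisson field of traps of unit intensity in $\R^d$. The traps have the shape of a Borel set $D$ of volume $0<|D|<\infty$, and they move as independent copies of a symmetric L\'evy process $X$. The particle survives up to time $t$ with probability $e^{-W_t(D)}$, where
\begin{equation}\label{W}
W_t(D):=\int_{\R^d}\P_x(X_s\in D\mbox{ for some }s\in[0,t])\dd x=\E_0\Big[{\rm Vol}\Big(\bigcup_{s\in[0,t]}(D+X_s)\Big)\Big]
\end{equation}
is the expected volume of the sausage based on $D$. Its counterpart for the exit problem is
\begin{equation}\label{Z}
Z_t(D):=\int_{\R^d}\P_x(X_s\in D\mbox{ for all }s\in[0,t])\dd x.
\end{equation}
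Let $D^*$ be the centered open ball with $|D^*|=|D|$. Suppose that $X$ coincides with its symmetric decreasing rearrangement. This means that its characteristic is $(0,a_0{\mathbb I}_d,\rho(|x|){\rm d}x)$, with $a_0\geq0$ and $\rho$ nonincreasing. Then
\begin{equation}\label{known}
W_t(D)\geq W_t(D^*)\qquad\mbox{and}\qquad Z_t(D)\leq Z_t(D^*).
\end{equation}
The first inequality is due to Peres and Sousi~\cite{PS12} for Brownian motion (see also \cite{D16}), and to Drewitz, Sousi and Sun~\cite{DSS14} for L\'evy processes. The second comes from the Brascamp--Lieb--Luttinger inequality \cite{BLL74}, see \cite{BM10}. Integrating in $t$, or letting $t\to\infty$, yields the classical comparisons of capacities and eigenvalues.

We ask how much is lost in (\ref{known}) when $D$ is not a ball. The distance to balls is measured as follows.

\begin{defin}
The {\em Fraenkel asymmetry} of $D$ is $\A(D):=\inf_{z\in\R^d}|D\,\triangle\,(D^*+z)|/|D|\in[0,2)$.
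\end{defin}

Throughout the paper, $d\geq2$, $X$ has characteristic $(0,a_0{\mathbb I}_d,\rho(|x|){\rm d}x)$, and
$$
\mbox{(U)}\qquad\mbox{either $\rho$ is strictly decreasing on $(0,\infty)$, or $\rho\equiv0$ and $a_0>0$.}
$$
Every nonconstant subordinate Brownian motion satisfies (U). Examples are the isotropic stable, relativistic stable and geometric stable processes, with or without an added Brownian motion. Compound Poisson processes are allowed, and $\rho$ need not be continuous or have any scaling property.

\begin{teo}\label{T:main}
Assume {\rm (U)}, and let $t,v>0$. There exists $c>0$ such that for every Borel set $D$ with $|D|=v$,
\begin{equation}\label{main}
W_t(D)\geq W_t(D^*)+c\,\A(D)^2\qquad\mbox{and}\qquad Z_t(D)\leq Z_t(D^*)-c\,\A(D)^2.
\end{equation}
For a given $X$, the constant can be chosen uniformly for $(t,v)$ in compact subsets of $(0,\infty)^2$.
\end{teo}

\begin{rmk}
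The model for (\ref{main}) is the theorem of Fusco, Maggi and Pratelli \cite{FMP08}: for every Borel set $U$ of finite positive volume,
\begin{equation}\label{FMP}
{\rm Per}(U)\geq{\rm Per}(U^*)\big(1+c_d\,\A(U)^2\big).
\end{equation}
Analogues with exponent $2$ are known for functionals given by a double integral over the set, such as fractional perimeters \cite{FFMMM15} and Riesz type energies \cite{BC15,C17,FL21}. These do not directly imply (\ref{main}), in which $D$ acts through a boundary condition. We know of no earlier stability estimate for $W_t$, even for the Wiener sausage.
\end{rmk}

A standard approach to such problems, which goes back to Hansen and Nadirashvili \cite{HN94}, is to apply an inequality like (\ref{FMP}) to the level sets of the survival probability. Only the level sets very close to $\partial D$ are known to inherit the asymmetry of $D$, and so the exponent is not sharp. For processes with jumps we do not follow the asymmetry along level sets. We cut the path at a jump, and reflect $D$ in a hyperplane. On one side of the hyperplane, let $F_+$ be the part of $D$ outside its mirror image, and $F_-$ the part of the mirror image outside $D$. Polarization improves (\ref{W}) and (\ref{Z}) by the measure of the paths which visit $F_+$ before the jump and $F_-$ after it. This gain is a {\em product} of two factors, which is the origin of the exponent $2$. The factors are then bounded from below in terms of $|F_+|$ and $|F_-|$. This needs no regularity of $D$, because it follows from (\ref{known}) itself, applied to the trap enlarged by $F_+$ or $F_-$.

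We borrow the notion of symmetric domination from \cite{DSS14}. The comparison under polarization is due to Baernstein and Taylor \cite{BT76} and, for paths, to Burchard and Schmuckenschl\"ager \cite{BS01}. Reflections enter the stability proofs of \cite{FMP08,BC15} in a different way, namely to reduce to symmetric sets. Brownian motion requires a separate argument. There we do use level sets, and show that the asymmetry of $D$ persists up to a macroscopic distance.

\subsection{Capacities and Eigenvalues}

Let $\Psi$ be the characteristic exponent of $X$, and let $\Ei(f):=(2\pi)^{-d}\int\Psi|\widehat f|^2$ be its Dirichlet form. For $q>0$, the $q$-capacity of $D$ is
\begin{equation}\label{Cq}
C^q(D):=q\int_{\R^d}\E_x[e^{-qT_D}]\dd x=q^2\int_0^\infty e^{-qt}W_t(D)\dd t,
\end{equation}
where $T_D:=\inf\{s\geq0:X_s\in D\}$. If $X$ is transient, then $C^0(D):=\lim_{q\downarrow0}C^q(D)$ for bounded $D$, and $C^0$ extends to unbounded sets by taking the supremum over bounded subsets. These capacities are inner and outer regular, and they agree with those defined from $\Ei$; see \cite[Section 1.3]{DSS14} and \cite{FOT11}. For open $D$, the principal Dirichlet eigenvalue is
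$$
\lambda(D):=\inf\{\Ei(f):f\in C_c^\infty(D),\ \|f\|_2=1\}.
$$
Watanabe \cite{W83} proved that $C^q(D)\geq C^q(D^*)$, and $\lambda(D)\geq\lambda(D^*)$ is the Faber--Krahn inequality for $X$.

\begin{teo}\label{T:cap}
Assume {\rm (U)}. Let $v>0$, and let $q>0$ ($q\geq0$ if $X$ is transient). There exists $c>0$ such that, whenever $|D|=v$,
\begin{align}
C^q(D)&\geq C^q(D^*)+c\,\A(D)^2&&\mbox{if $D$ is a Borel set},\label{cap}\\
\lambda(D)&\geq\lambda(D^*)+c\,\A(D)^2&&\mbox{if $D$ is open}.\label{FK}
\end{align}
\end{teo}

\begin{rmk}\label{R:history}
For Brownian motion, (\ref{FK}) is the theorem of Brasco, De Philippis and Velichkov \cite{BDV15}, and (\ref{cap}) with $q=0$, $d\geq3$ and $D$ open is the theorem of De Philippis, Marini and Mukoseeva \cite{DMM21}. We quote these two cases and do not reprove them. Their proofs combine a selection principle with the regularity theory of free boundaries.

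For the isotropic $\alpha$-stable process, $0<\alpha<2$, $\lambda$ is the first eigenvalue of $(-\Delta)^{\alpha/2}$ and $C^0$ is the Riesz capacity. Brasco, Cinti and Vita \cite{BCV20} proved (\ref{FK}), and Cinti, Ognibene and Ruffini \cite{COR22} proved (\ref{cap}) for $q=0$, both with $\A(D)^{6/\alpha}$ in place of $\A(D)^2$. They used the Caffarelli--Silvestre extension, and left the sharp exponent open. Theorem~\ref{T:cap} determines it. For recent work on other extremal problems for Riesz capacities, see \cite{CL24,De26}.
\end{rmk}

\begin{rmk}\label{R:sharp}
The exponent $2$ is optimal for every subordinate Brownian motion. Indeed, then $\Psi(\xi)$ is a concave function of $|\xi|^2$ which vanishes at $0$. Let $M:={\rm diag}(e^\epsilon,e^{-\epsilon},1,\dots,1)$. For radial $f$, Jensen's inequality on spheres gives
$$
\Ei(f\circ M)=(2\pi)^{-d}\int\Psi(M\xi)|\widehat f(\xi)|^2\dd\xi\leq\frac{{\rm Tr}M^2}{d}\,\Ei(f)=(1+O(\epsilon^2))\,\Ei(f).
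$$
Hence $\lambda$, $C^q$ and the torsional rigidity $\int_0^\infty Z_t\dd t=\sup_f(\int f)^2/\Ei(f)$ change by $O(\epsilon^2)$ when a centered ball is replaced by its image under $M^{-1}$, whose asymmetry is of order $\epsilon$. This shows optimality in Theorem~\ref{T:cap}. By Fatou's lemma, it also shows optimality in (\ref{main}) for almost every $t$.
\end{rmk}

\subsection{Outline}

Section~\ref{S:jump} proves Theorem~\ref{T:main} when $X$ has jumps, and Section~\ref{S:BM} treats Brownian motion. Theorem~\ref{T:cap} is deduced in Section~\ref{S:cap}. Section~\ref{S:open} lists some open questions, and Appendix~\ref{S:dom} contains the facts on symmetric domination that we need.

\section{Proof of Theorem~\ref{T:main} for Processes with Jumps}\label{S:jump}

We write $B_r$ for the centered open ball of radius $r$, and $B=B_R:=D^*$. Both inequalities in (\ref{main}) compare a trap $K$ with a symmetric trap $K_B$, and we treat them together using the following notation.
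\begin{itemize}
\item {\em Sausage case:} $K:=D$ and $K_B:=B$. The class $\Ci$ consists of the $f:\R^d\to[0,1]$ with $1-f$ integrable, and $f^\sharp:=1-(1-f)^*$. A function is {\em monotone} if it is radial and nondecreasing.
\item {\em Exit case:} $K:=D^c$ and $K_B:=B^c$. The class $\Ci$ consists of the integrable $f:\R^d\to[0,1]$, and $f^\sharp:=f^*$. A function is {\em monotone} if it is radial and nonincreasing.
\end{itemize}
Here $f^*$ is the symmetric decreasing rearrangement. For $f,g\in\Ci$, we write $g\succ f$ if $g$ is monotone and
\begin{equation}\label{dom}
\int(g\,\theta^\sharp-f\,\theta)\geq0\qquad\mbox{for all }\theta\in\Ci.
\end{equation}
The properties of $\succ$ are collected in Lemma~\ref{L:dom}. A superscript $B$ indicates that $K$ is replaced by $K_B$. The letters $c,C$ denote positive constants which do not depend on $D$ or on the time step, and which are locally uniform in $(t,v)$.

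For a time step $h=t/n$, let
$$
S_nf(x):=\E_x\big[f(X_{nh});\ X_0,X_h,\dots,X_{nh}\notin K\big].
$$
The theorem follows from an estimate in discrete time which is uniform in $h$.

\begin{prop}\label{P:disc}
Suppose that $\rho$ is strictly decreasing. There exist $c,h_0>0$, locally uniform in $(t,v)$, such that $\int(S_n^B1-S_n1)\geq c\,\A(D)^2$ whenever $h\leq h_0$ and $|D|=v$.
\end{prop}

\noindent{\bf Proof of Theorem~\ref{T:main} when $\rho\not\equiv0$.} The probability of avoiding $K$ throughout $[0,t]$ is at most $S_n1$. It therefore suffices to check that $S_n^B1$ converges in $L^1$, along $n=2^k$, to the probability of avoiding $K_B$ throughout $[0,t]$. In the sausage case this holds because $B$ is open and $X$ is right-continuous. In the exit case, $\lim\int S_n^B1$ lies between $Z_t(B)$ and $Z_t(\overline B)$. These are equal, since the interior of the convex set $\bigcap_s(\overline B-X_s)$ is contained in $\bigcap_s(B-X_s)$. \qed

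\bigskip\noindent{\bf Proof of Proposition~\ref{P:disc}.} We call $\delta:=\int(S_n^B1-S_n1)\geq0$ the {\em deficit}. Since $\A(D)\leq2$, we may assume that $\delta$ is smaller than any given constant.

\medskip\noindent{\bf Step 1: Cutting the path at its jumps.} Write $\rho/(1+\rho)=\beta\kappa$, where $\beta>0$ and $\kappa$ is a radial probability density on $\R^d$. Then $\kappa$ is bounded and strictly decreasing, and $\rho-\beta\kappa=\rho^2/(1+\rho)$ is decreasing. Thus $X$ is the sum of a L\'evy process $Y$ with jump density $\rho-\beta\kappa$ and an independent compound Poisson process with rate $\beta$ and jump law $\kappa$. By \cite{W83}, the laws of $X_h$ and $Y_h$ are {\em symmetric decreasing}: they consist of a radial nonincreasing density and possibly an atom at $0$. Let $P$ be convolution with the law of $Y_h$, and let $\kappa_h:=P\kappa$. The function $\kappa_h$ is radial and nonincreasing, and it converges a.e.\ to $\kappa$ as $h\to0$. Hence for all $\eta,L>0$ and all small $h$,
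\begin{equation}\label{strict}
\kappa_h(r)-\kappa_h(r+\eta)\geq c(\eta,L)>0\qquad\mbox{for }0\leq r\leq L.
\end{equation}
We will use this for finitely many pairs $(\eta,L)$, none of which depends on $D$. This determines $h_0$.

Let $\Pi_i$ be defined like $S_i$ with $Y$ in place of $X$, and let $\phi_i:=\Pi_i1$. Thus $\phi_0=1_{K^c}$ and $\phi_i=1_{K^c}P\phi_{i-1}$. Define
$$
\delta_i:=\int(\phi_i^B-\phi_i),\qquad\Delta_{ij}:=\int\big(\phi_j^B\cdot\kappa_h*\phi_i^B-\phi_j\cdot\kappa_h*\phi_i\big)=\Delta_{ji}.
$$
By Lemma~\ref{L:dom}, these are nonnegative for every set $D$ of volume $v$.

For monotone $g\in\Ci$, let $\iota(g):=\inf\{\kappa_h*\Pi_i^Bg(x):i\leq n,\ x\notin K_B\}$. Since $Y$ is symmetric, $\pi_0:=\P_0(\sup_{s\leq t}|Y_s|<R/2)$ is positive. In the exit case, $\int\Pi_i^Bg=\int g\phi_i^B\geq\pi_02^{-d}\int_Bg$. In the sausage case, if $g\geq1/2$ outside $B_L$, then $\Pi_i^Bg\geq\pi_0/2$ outside $B_{L+2R}$. With (\ref{strict}), this gives
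\begin{equation}\label{iota}
\iota(g)\geq
\begin{cases}
c\int_Bg&\mbox{in the exit case},\\
c(L)&\mbox{in the sausage case, if $g\geq1/2$ outside $B_L$}.
\end{cases}
\end{equation}
In particular, $\kappa_h*\phi_l^B\geq c$ off $K_B$ for all $l\leq n$.

Now condition on the number of jumps of the compound Poisson process in each of the $n$ steps. By Lemma~\ref{L:dom}, every conditional deficit is nonnegative, and $\delta$ is their average. The event that there is no jump shows that $\delta_n\leq e^{\beta t}\delta$. Next let $0\leq i,j\leq N:=\lfloor n/3\rfloor$ and $l:=n-i-j-2$. With probability $e^{-\beta t}(\beta h)^2$, there is one jump in step $i+1$, one in step $i+j+2$, and no other. The conditional deficit is then
$$
\int\Big(\kappa_h*\phi_l^B\cdot\Pi_j^B(\kappa_h*\phi_i^B)-\kappa_h*\phi_l\cdot\Pi_j(\kappa_h*\phi_i)\Big)\geq c\,\Delta_{ij},
$$
by Lemma~\ref{L:dom}(c) and the symmetry of $\Pi_j$. The same lemma gives $\Delta_{ij}\geq c\,\delta_j$. Writing $\av{\cdot}$ for the average over the indices $i,j\in\{0,\dots,N\}$, we conclude that
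\begin{equation}\label{cut}
\av{\Delta_{ij}}+\av{\delta_i}+\delta_n\leq C\delta.
\end{equation}

\medskip\noindent{\bf Step 2: Reduction to a bounded set.} Let $u_i:=1-\phi_i$ in the sausage case and $u_i:=\phi_i$ in the exit case. Since $\phi_i^B\succ\phi_i^\sharp$, Lemma~\ref{L:dom} gives
$$
\Delta_{ij}\geq\int u_j^*\cdot\kappa_h*u_i^*-\int u_j\cdot\kappa_h*u_i.
$$
Decompose $u_i$, $u_j$ and $\kappa_h$ into level sets. By the Riesz rearrangement inequality, each triple of level sets contributes a nonnegative amount to the right-hand side. In the exit case, all level sets of $u_i$ have volume at most $v$. In the sausage case, we keep only the levels in $(1/2,1)$. These level sets contain $D$, and their volume is at most $2\int u_n\leq C$ by (\ref{cut}). In both cases, the rearranged level sets lie in a fixed ball $B_{r_0/2}$. For a level set $B_r$ of $\kappa_h$ with $r\geq r_0$, the contribution is thus the measure of the pairs $(x,y)$ in the two level sets with $|x-y|\geq r$. By (\ref{strict}), with $L_1:=r_0+1$,
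$$
\iint_{|x-y|>L_1}\widetilde u_i(x)\widetilde u_j(y)\dd x\dd y\leq C\Delta_{ij},
$$
where $\widetilde u_i:=1_D$ in the sausage case and $\widetilde u_i:=\phi_i$ in the exit case. Also $\int\widetilde u_j\geq\int\widetilde u_n\geq c$ by (\ref{cut}). Averaging over $i$, $j$ and $y$, we find $z\in\R^d$ with
$$
\int_{|x-z|>L_1}\av{\widetilde u_i}(x)\dd x\leq C\delta.
$$
Let $D_0:=D\cap(z+B_{L_1+1})$. Then
\begin{equation}\label{tail}
|D\setminus D_0|\leq C\delta.
\end{equation}
This is immediate in the sausage case. In the exit case, apply Lemma~\ref{L:vol} below with $F=D\setminus D_0$, $U=\{|x-z|>L_1\}$, $Q=P$, $g_i=\phi_i$ and a smooth cutoff $\theta$. The hypothesis on $\theta$ follows from the generator bound
\begin{equation}\label{gen}
\|P\theta-\theta\|_\infty\leq Ch\|\theta\|_{C^2}.
\end{equation}
After a translation, $D_0$ has its centroid at $0$, and $D_0\subset B_L$ with $L:=2L_1+2$. Moreover $|D_0|\geq v/2$.

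\medskip\noindent{\bf Step 3: The gain from polarization.} Let $H$ be an open half-space, let $\sigma$ be the reflection in $\partial H$, and write $\bar f:=f\circ\sigma$. Define
$$
Qf:=1_H\,P\big(f1_H-\overline{f1_H}\big).
$$
This operator is symmetric. Since the law of $Y_h$ is symmetric decreasing, $0\leq Qf\leq Pf$ for $f\geq0$. Furthermore,
\begin{equation}\label{cone}
f\geq0\mbox{ on }H,\quad f+\bar f\geq0\qquad\Longrightarrow\qquad Pf\geq Qf\geq0\mbox{ on }H,\quad Pf+\overline{Pf}\geq0.
\end{equation}
The polarized trap $K^H$ is the set which equals $K\cap\sigma K$ in $H$ and $K\cup\sigma K$ in $H^c$. It corresponds to another set of volume $v$. Let $\psi_i$ be defined like $\phi_i$ with $K^H$ in place of $K$. We claim that
\begin{equation}\label{pol}
g_i^+:=(\psi_i-\phi_i)1_H,\qquad g_i^-:=(\psi_i-\bar\phi_i)1_H,\qquad e_i:=(\psi_i+\bar\psi_i-\phi_i-\bar\phi_i)1_H
\end{equation}
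are nonnegative. This follows by induction. By (\ref{cone}), the three inequalities are preserved by $P$. Killing changes nothing at a pair $x\in H$, $\sigma x$ if neither point is in $K$, and it sets all values to zero if both are. If exactly one is in $K$, it keeps $\psi(x)$ and one of $\phi(x),\bar\phi(x)$, and sets the other two values to zero. In each case the inequalities persist.

Note that $\int e_i=\int(\psi_i-\phi_i)\leq\delta_i$, because the deficits of $K^H$ are nonnegative. For the same reason,
$$
\Delta_{ij}\geq\int\big(\psi_j\cdot\kappa_h*\psi_i-\phi_j\cdot\kappa_h*\phi_i\big).
$$
Split each function into its even and odd parts under $\sigma$. The mixed terms vanish, and the even parts contribute a nonnegative amount because $e_i,e_j\geq0$. On $H$ we have $\psi_i-\bar\psi_i=g_i^++g_i^--e_i$ and $\phi_i-\bar\phi_i=g_i^--g_i^+$. With
$$
\Lambda(f,f'):=\int_H\int_Hf(x)\big(\kappa_h(x-y)-\kappa_h(x-\sigma y)\big)f'(y)\dd x\dd y,
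$$
whose kernel is nonnegative, we therefore obtain
\begin{align*}
\Delta_{ij}&\geq\tfrac12\Lambda(g_i^++g_i^--e_i,\ g_j^++g_j^--e_j)-\tfrac12\Lambda(g_i^--g_i^+,\ g_j^--g_j^+)\\
&\geq\Lambda(g_i^+,g_j^-)-\delta_i-\delta_j.
\end{align*}
The last line uses $0\leq g^\pm\leq1$ and $\int\kappa_h=1$.

Fix $\ell\in(0,1)$, to be chosen in Step 4. Let $\zeta(x):={\rm dist}(x,\partial H)$, and let $U:=H\cap\{\zeta>\ell/2\}\cap B_{3L+1}$. For $x,y\in U$ we have $|x-\sigma y|^2\geq|x-y|^2+\ell^2$. By (\ref{strict}), the kernel of $\Lambda$ is at least $c_\ell>0$ on $U\times U$. Averaging over $i$ and $j$, and using (\ref{cut}), gives the key estimate
\begin{equation}\label{product}
\av{\int_Ug_i^+}\av{\int_Ug_j^-}\leq C_\ell\,\delta.
\end{equation}

To bound the first factor from below, we apply Lemma~\ref{L:vol} to the trap $K^H$, the functions $g_i^+$, and the set
$$
F=(K\setminus\sigma K)\cap H_\ell,\qquad H_\ell:=H\cap\{\zeta>\ell\}\cap B_{3L}.
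$$
On $H\cap K$ we have $g_i^+=\psi_i$. On $H\setminus K$ we have $g_i^+=P(\psi_{i-1}-\phi_{i-1})\geq Qg_{i-1}^+$ by (\ref{cone}), and outside $H$ both $g_i^+$ and $Qg_{i-1}^+$ vanish. For $\theta$ we take a cutoff in $C_c^\infty(U)$ which equals $1$ on $H_\ell$ and has $\|\theta\|_{C^2}\leq C_\ell$, and we apply (\ref{gen}) to $\theta-\bar\theta$. The deficits of $K^H$ are at most $\delta_i$, so the lemma gives $|F|\leq C_\ell\av{\int_Ug_i^+}+C\delta$. The second factor is treated in the same way, with $K$ and $\sigma K$ interchanged. In both the sausage and the exit case, we conclude that for every $H$,
\begin{equation}\label{min}
\min\big\{|(D\setminus\sigma D)\cap H_\ell|,\ |(\sigma D\setminus D)\cap H_\ell|\big\}\leq C_\ell\sqrt\delta.
\end{equation}
By (\ref{tail}), this remains true with $D_0$ in place of $D$.

\medskip\noindent{\bf Step 4: Conclusion.} Let $a:=|D_0\setminus D_0^*|$. Consider $H=\{x:x\cdot\omega>b\}$, with $|\omega|=1$ and $0\leq b\leq L$. The sets $F_+:=(D_0\setminus\sigma D_0)\cap H$ and $F_-:=(\sigma D_0\setminus D_0)\cap H$ lie in $B_{3L}$. For $x\in H$ we have $|\sigma x|\leq|x|$, so either $x\notin D_0^*$ or $\sigma x\in D_0^*$. Hence $|F_+|\leq2a$. Also $|F_-|\leq2a+|\sigma D_0^*\setminus D_0^*|\leq2a+Cb$. Since $D_0$ has centroid $0$,
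$$
\int_{F_+}\zeta+b\,|D_0|=\int_{F_-}\zeta.
$$
By (\ref{min}), either $\int_{F_+}\zeta\leq C_\ell\sqrt\delta+2\ell a$, or $\int_{F_-}\zeta\leq C_\ell\sqrt\delta+2\ell a+C\ell b$. If $C\ell\leq v/2$, then the second alternative implies the first. So the first holds for all these $H$, and Lemma~\ref{L:geom} below gives
$$
c_0\,a\leq C_\ell\sqrt\delta+2\ell a,
$$
where $c_0$ does not depend on $\ell$. Choosing also $\ell\leq c_0/4$, we get $a\leq C\sqrt\delta$. Together with (\ref{tail}), this shows that $\A(D)\leq C\sqrt\delta$. \qed

\bigskip
It remains to prove the two lemmas. The first says that a set $F$ outside an almost optimal trap must be visited by an amount of surviving paths proportional to $|F|$, and that these paths can be detected near $F$.

\begin{lem}\label{L:vol}
Let $K$ be the trap associated with any set of volume $v$, and let $\phi_i,\delta_i$ be as in Step 1. Let $F\subset K^c$ have finite volume, and let $U\supset F$. Let $Q$ be a symmetric operator with $0\leq Qf\leq Pf$ for $f\geq0$. Suppose that $\theta$ and $g_0,\dots,g_N\geq0$ satisfy
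$$
1_F\leq\theta\leq1_U,\qquad\theta-Q\theta\leq M/n,\qquad g_i\geq\phi_i\mbox{ on }F,\qquad g_i\geq\min\{\phi_i,Qg_{i-1}\}\mbox{ for }i\geq1.
$$
Then $c\,|F|\leq(1+M)\av{\int_Ug_i}+\av{\delta_i}$.
\end{lem}

\noindent{\bf Proof.} Let $\phi_i'$ be defined like $\phi_i$ for the trap $K\cup F$, and let $w_i:=\phi_i-\phi_i'\geq0$. Let $B'$ be the centered ball of volume $v+|F|$ in the sausage case and $v-|F|$ in the exit case, and denote its radius by $R\pm\epsilon$. By Lemma~\ref{L:dom} for the trap $K\cup F$,
\begin{equation}\label{wlow}
\int w_i\geq\int(\phi_i^B-\phi_i^{B'})-\delta_i\geq c\,|F|-\delta_i.
\end{equation}
To justify the second inequality, let $\Gamma:=\{Y_0,Y_h,\dots,Y_{ih}\}$ with $Y_0=0$, and use the Brunn--Minkowski inequality. In the sausage case, if $|B-\Gamma|=|B_r|$, then $r\geq R$ and $|B'-\Gamma|\geq|B_{r+\epsilon}|$. The volume thus increases by at least $|F|$. In the exit case, if $|\bigcap_{\gamma\in\Gamma}(B-\gamma)|=|B_r|$, then $|\bigcap_{\gamma\in\Gamma}(B'-\gamma)|\leq|B_{(r-\epsilon)_+}|$. With probability at least $\pi_0$ we have $r\geq R/2$, and the volume then decreases by at least $c|F|$.

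Next let $y_i:=\min\{g_i,w_i\}$ and $r_i:=w_i-\theta y_i\geq0$. On $K$ we have $w_i=0$, and on $F$ we have $w_i=\phi_i=y_i$. So $r_i=0$ on $K\cup F$, and $r_0\equiv0$. Off $K\cup F$, we have $w_i=Pw_{i-1}\geq Qy_{i-1}$, and hence also $g_i\geq\min\{w_i,Qy_{i-1}\}=Qy_{i-1}$. It follows that
$$
r_i\leq Pw_{i-1}-\theta\,Qy_{i-1}
$$
off $K\cup F$. The right-hand side is nonnegative, so this holds everywhere. Integrating, and noting that $\theta-Q\theta\leq0$ outside $U$, we get
$$
\int r_i\leq\int r_{i-1}+\int y_{i-1}(\theta-Q\theta)\leq\int r_{i-1}+\frac Mn\int_Ug_{i-1}.
$$
Therefore $\int w_m\leq\int_Ug_m+M\av{\int_Ug_i}$ for $m\leq N$. Average over $m$ and use (\ref{wlow}). \qed

\medskip
The second lemma says that some reflection detects the asymmetry to first order.

\begin{lem}\label{L:geom}
Let $G\subset B_L$ be a Borel set with $|G|\geq v/2$. For $H=\{x:x\cdot\omega>b\}$, let $I(\omega,b):=\int_{(G\setminus\sigma G)\cap H}\zeta$. Then
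$$
I_{\max}:=\sup\{I(\omega,b):|\omega|=1,\ 0\leq b\leq L\}\geq c_0\,|G\setminus G^*|,
$$
where $c_0>0$ depends only on $d$, $L$ and $v$.
\end{lem}

\noindent{\bf Proof.} The hyperplane which bisects $x$ and $y$, with $|x|>|y|$, has distance $b(x,y):=\frac{|x|^2-|y|^2}{2|x-y|}$ from the origin. For fixed $x$, the map $(\omega,b)\mapsto y=\sigma x$ satisfies ${\rm d}y=2|x-y|^{d-1}{\rm d}b\dd\omega$, and $\zeta(x)=|x-y|/2$. Hence for $0<b_0\leq L$,
\begin{equation}\label{pairs}
Cb_0I_{\max}\geq\int_{S^{d-1}}\int_0^{b_0}I(\omega,b)\dd b\dd\omega=\frac14\iint_{\Omega(b_0)}|x-y|^{2-d}\dd x\dd y\geq c\,|\Omega(b_0)|,
\end{equation}
where $\Omega(b_0):=\{(x,y)\in G\times G^c:|x|>|y|,\ b(x,y)\leq b_0\}$. This also holds for $b_0>L$, since $I(\omega,b)=0$ for $b>L$.

Let $G^*=B_r$, and assume that $a:=|G\setminus B_r|=|B_r\setminus G|$ is positive. If $|B_{r/2}\setminus G|\geq a/2$, then $\Omega(L)$ contains $(G\setminus B_{r/2})\times(B_{r/2}\setminus G)$, which has measure at least $ca$. In this case (\ref{pairs}) with $b_0=L$ finishes the proof.

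Otherwise $G^c\cap\{r/2\leq|y|<r\}$ has volume at least $a/2$. Let $s:=C_1a$, where $C_1$ is such that every centered shell of width $s$ and inner radius at least $r/2$ has volume at least $2a$. Call $x\in G$ and $y\in G^c$ {\em partners} if $0<|x|-|y|\leq2s$. There is a set of volume at least $a/4$, each point of which has partners of volume at least $a/2$. To see this, distinguish three cases.
\begin{itemize}
\item The set $G^c\cap\{r/2\leq|y|<r-s\}$ has volume at least $a/4$. For $y$ in this set, the shell $\{|y|<|x|<|y|+s\}$ lies in $B_r$, so it meets $G$ in volume at least $a$.
\item The set $G\cap\{|x|>r+s\}$ has volume at least $a/2$. For $x$ in this set, the shell $\{|x|-s<|y|<|x|\}$ lies outside $B_r$, so it meets $G^c$ in volume at least $a$.
\item If neither holds, then $G^c\cap\{r-s\leq|y|<r\}$ and $G\cap\{r\leq|x|\leq r+s\}$ have volumes at least $a/4$ and $a/2$. Every point of the first is a partner of every point of the second.
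\end{itemize}
The partners of a point that lie within distance $\eta$ of it have volume at most $Cs\eta^{d-1}$. Since $d\geq2$, this is at most $a/4$ for a small constant $\eta$. The pairs of partners with $|x-y|\geq\eta$ thus have measure at least $a^2/16$, and they satisfy $b(x,y)\leq2Ls/\eta$. Taking $b_0:=2Ls/\eta=Ca$ in (\ref{pairs}) gives $I_{\max}\geq c_0a$. \qed

\section{Proof of Theorem~\ref{T:main} for Brownian Motion}\label{S:BM}

We first show that the deficit at time $t$ controls the deficit in a time-independent variational problem. In the sausage case this is a condenser problem, which is treated in Lemma~\ref{L:cond}.

\medskip\noindent{\bf Proof of Theorem~\ref{T:main} when $\rho\equiv0$.} After a time change, $X$ has generator $\Delta$. We may assume that $D$ is a bounded open set with smooth boundary. Indeed, in the sausage case we approximate a Borel set from inside by compact sets, and a compact set from outside by smooth ones. In the exit case we approximate a Borel set from outside by open sets, and an open set from inside by smooth ones. The first approximation uses only monotonicity, and the second the continuity of paths. The quantities $W_t(B_r)$ and $Z_t(B_r)$ are continuous in $r$, and the constants below are locally uniform in $(t,v)$.

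Let $\phi_s(x)$ be the probability of avoiding $K$ during $[0,s]$ when $X_0=x$, and let $\delta:=\int(\phi_t^B-\phi_t)$. We may assume that $\delta$ is small. Lemma~\ref{L:dom} and time discretization give $\phi_s^B\succ\phi_s$. Hence
$$
m_s(\tau):=\int\big((\phi_s^B-\tau)_+-(\phi_s-\tau)_+\big)\geq\int(\phi_s^B-\phi_s^\sharp)1_{\{\phi_s^\sharp>\tau\}}\geq0.
$$
In particular $\sup\phi_s\leq\sup\phi_s^B$, and $m_s$ vanishes above this level. On the closure of $K_B^c$, the function $\phi_s^B$ is smooth in $(s,|x|^2)$, $s>0$, and its derivative in $|x|^2$ does not vanish. This follows from the strong maximum principle and Hopf's lemma. Let $J:=[t/4,3t/4]$. Set $\tau_1:=1$ in the exit case, and $\tau_1:=\max\{\phi_s^B(x):s\in J,\ |x|=2R\}<1$ in the sausage case. We claim that
\begin{equation}\label{m}
\int_0^{\tau_1}m_s(\tau)\dd\tau\leq C\delta\qquad\mbox{for }s\in J.
\end{equation}
Let $F$ be the increasing function with $F(\phi_s^B)=\phi_{t-s}^B$. Then $F'\geq c$ on the part of its domain below $\tau_1$. Let $\Gamma_1$ and $\Gamma_2$ be the primitives of $F$ and $F^{-1}$ which vanish at $0$. Young's inequality gives $\phi_s\phi_{t-s}\leq\Gamma_1(\phi_s)+\Gamma_2(\phi_{t-s})$, with equality for the ball. By reversibility and the Markov property,
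$$
\delta=\int(\phi_s^B\phi_{t-s}^B-\phi_s\phi_{t-s})\geq\int m_s\dd F+\int m_{t-s}\dd F^{-1},
$$
and (\ref{m}) follows.

Let $\gamma(s,\tau)$ be smooth on $(0,t)\times[0,1]$, with support in $J\times[0,\tau_1]$. Differentiate $\int\gamma(s,\tau)m_s(\tau)\dd\tau$ in $s$, use the heat equation, and integrate by parts in $x$. There is no boundary term, because $\phi_s=0$ on $\partial D$. Integrating in $s$, we obtain
\begin{equation}\label{energy}
\iint\Big(\gamma(s,\phi_s)|\nabla\phi_s|^2-\gamma(s,\phi_s^B)|\nabla\phi_s^B|^2\Big)\dd x\dd s=-\iint\partial_s\gamma(s,\tau)\,m_s(\tau)\dd\tau\dd s\leq C_\gamma\delta.
\end{equation}
Also, for smooth $\Gamma$ with $\Gamma'(0)=0$ and $\Gamma''=0$ on $(\tau_1,1]$, and for $s\in J$,
\begin{equation}\label{linear}
\Big|\int\big(\Gamma(\phi_s)-\Gamma(\phi_s^B)\big)\Big|=\Big|\int_0^{\tau_1}\Gamma''m_s\Big|\leq C\|\Gamma''\|_\infty\delta.
\end{equation}
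Fix a smooth probability density $\chi$ supported in the interior of $J$.

\medskip\noindent{\em Exit case.} Let $G_s$ be the smooth function for which $G_s(\phi_s^B)$ is the positive first eigenfunction of $B$, normalized in $L^2$. Then $G_s(0)=0$, and $u_s:=G_s(\phi_s)\in H_0^1(D)$. By (\ref{energy}) with $\gamma=\chi(s)G_s'(\tau)^2$, some $s\in J$ satisfies $\int|\nabla u_s|^2\leq\lambda(B)+C\delta$. By (\ref{linear}) with $\Gamma=G_s^2$, we have $\int u_s^2\geq1-C\delta$. Thus $\lambda(D)\leq\lambda(B)+C\delta$. Inequality (\ref{FK}) for the Laplacian \cite{BDV15} now gives $\A(D)^2\leq C\delta$.

\medskip\noindent{\em Sausage case.} Let $\Phi(r):=\int_R^r{\rm Per}(B_{r'})^{-1}{\rm d}r'$ and $b_0:=\Phi(2R)/2$. Define $G_s$ on $[0,1)$ by $G_s(\phi_s^B(x))=\Phi(|x|)$ for $|x|\geq R$, and let $u_s:=G_s(\phi_s)$. For a function $u$ and a level $b$, let $r(b)$ be the radius of the ball of volume $|\{u<b\}|$, and set
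$$
\epsilon(u,b):=\Big(\int_{\{u<b\}}|\nabla u|^2-b\Big)+\big(\Phi(r(b))-b\big).
$$
Both terms vanish for $u=u_s^B$. We average $\epsilon(u_s,b)$ with respect to $\chi(s)\chi_1(b)\dd s\dd b$, where $\chi_1$ is a smooth probability density supported in $(b_0,2b_0)$. The first term has average at most $C\delta$, by (\ref{energy}) with $\gamma=\chi(s)G_s'(\tau)^2\int_{G_s(\tau)}^\infty\chi_1$. As a function of $|B_r|$, $\Phi(r)$ is concave, with derivative ${\rm Per}(B_r)^{-2}$. The second term is therefore at most
$$
k(b)\big(|\{u_s<b\}|-|\{u_s^B<b\}|\big),\qquad k(b):={\rm Per}(B_{\Phi^{-1}(b)})^{-2}.
$$
This has average at most $C\delta$, by (\ref{linear}) with $\Gamma(\tau)=\int_{G_s(\tau)}^\infty\chi_1k$. Hence $\epsilon(u_s,b)\leq C\delta$ for some $s\in J$ and $b\in(b_0,2b_0)$. On each component of $\overline D^{\,c}$, the function $\phi_s$ is positive, real analytic and nonconstant, so $\nabla u_s\neq0$ a.e.\ there. Lemma~\ref{L:cond} below then gives $\A(D)^2\leq C\delta$. \qed

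\begin{lem}\label{L:cond}
Let $D$ be a bounded smooth open set with $|D|=|B_R|$, and let $b\in[b_0,2b_0]$. Let $u\geq0$ be locally Lipschitz, with $\{u=0\}=\overline D$ and $\{u\leq b\}$ bounded. Suppose that $u$ is smooth off $\overline D$, and that $\nabla u\neq0$ a.e.\ there. Then $\A(D)^2\leq C\epsilon(u,b)$.
\end{lem}

\noindent{\bf Proof.} Write $\epsilon:=\epsilon(u,b)$, $U_\tau:=\{u<\tau\}$, $p_\tau:={\rm Per}(U_\tau)$ and $p_\tau^*:={\rm Per}(B_{r(\tau)})\leq p_\tau$. Almost every level $\tau$ is regular. By the coarea formula, $r$ is absolutely continuous and strictly increasing, with $r(0):=r(0+)=R$ and $p_\tau^*r'(\tau)=\int_{\{u=\tau\}}|\nabla u|^{-1}$. Let $w:=p_u^*|\nabla u|$ and $V:=\{0<u<b\}$. Expanding the square and using the coarea formula gives the identity
\begin{equation}\label{identity}
\int_V\frac{(w-1)^2}{(p_u^*)^2}\dd x+2\int_0^b\Big(\frac{p_\tau}{p_\tau^*}-1\Big)\dd\tau=\epsilon.
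\end{equation}
We may assume that $\epsilon$ is small. By (\ref{identity}) and the Cauchy--Schwarz inequality,
$$
\Phi(r(b))=\int_V(p_u^*)^{-2}\leq\int_V\frac{w+|w-1|}{(p_u^*)^2}\leq b+\frac\epsilon2+\sqrt{\epsilon\,\Phi(r(b))}.
$$
Hence $r(b)\leq3R$, and (\ref{identity}) yields
\begin{equation}\label{small}
\int_V|w-1|\leq C\sqrt\epsilon,\qquad\int_0^bp_\tau^*(p_\tau-p_\tau^*)\dd\tau\leq C\epsilon.
\end{equation}
Choose $\tau_0\in(0,b)$ with $p_{\tau_0}-p_{\tau_0}^*\leq C\epsilon$. By (\ref{FMP}), after a translation, $|U_{\tau_0}\setminus B_{r(\tau_0)}|\leq C\sqrt\epsilon$.

We now transfer this bound to $D$. Let $\Omega:=\{x\in U_{\tau_0}:|x|>r(u(x))\}$, and set $\Omega_1:=\Omega\cap\{u>0\}$ and $\Omega_2:=\Omega\cap B_{r(\tau_0)}$. Computing $|\Omega|$ in two ways gives
$$
|D\setminus B_R|+|\Omega_1|=|U_{\tau_0}\setminus B_{r(\tau_0)}|+|\Omega_2|.
$$
Let $\alpha_\tau\leq p_\tau^*$ be the area of $U_\tau\cap\partial B_{r(\tau)}$. Polar coordinates give $|\Omega_2|=\int_0^{\tau_0}\alpha_\tau r'(\tau)\dd\tau$. The radial projection of $\partial U_\tau\setminus\overline B_{r(\tau)}$ onto $\partial B_{r(\tau)}$ is a contraction, and its image contains $U_\tau\cap\partial B_{r(\tau)}$. So $\partial U_\tau\setminus\overline B_{r(\tau)}$ has area at least $\alpha_\tau$, and the coarea formula gives $\int_{\Omega_1}w\geq\int_0^{\tau_0}\alpha_\tau p_\tau^*\dd\tau$. Therefore
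$$
|\Omega_2|-|\Omega_1|\leq\int_0^{\tau_0}p_\tau^*\big(r'(\tau)-p_\tau^*\big)_+\dd\tau+\int_V|w-1|.
$$
Finally,
$$
p_\tau^*\big(r'(\tau)-p_\tau^*\big)=\int_{\{u=\tau\}}\frac{1-w}{|\nabla u|}+p_\tau^*(p_\tau-p_\tau^*).
$$
By the coarea formula and (\ref{small}), $|\Omega_2|-|\Omega_1|\leq C\sqrt\epsilon$. Thus $|D\setminus B_R|\leq C\sqrt\epsilon$. \qed

\section{Proof of Theorem~\ref{T:cap}}\label{S:cap}

For $q>0$, (\ref{cap}) follows from (\ref{Cq}) and Theorem~\ref{T:main}. By Remark~\ref{R:history} and outer regularity, it remains to treat $C^0$ and $\lambda$ when $\rho$ is strictly decreasing. These describe the limit $t\to\infty$, so we need a version of Theorem~\ref{T:main} which can be iterated. Let
$$
\Si f(x):=\E_x[f(X_1);\ X_s\notin K\mbox{ for all }s\in[0,1]].
$$

\begin{lem}\label{L:weight}
Suppose that $\rho$ is strictly decreasing, and let $f,g\in\Ci$. Then
$$
\int\big(g^\sharp\,\Si^Bf^\sharp-g\,\Si f\big)\geq
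\begin{cases}
c\,\A(D)^2\int_Bf^*\int_Bg^*&\mbox{in the exit case},\\
c(L)\,\A(D)^2&\mbox{in the sausage case, if $f^\sharp,g^\sharp\geq1/2$ outside $B_L$}.
\end{cases}
$$
\end{lem}

\noindent{\bf Proof.} As in Section~\ref{S:jump}, it suffices to prove this for $S_n$ in place of $\Si$, with $h=1/n$ small. We again condition on the jumps of the compound Poisson process, and all conditional deficits are nonnegative. With probability at least $c$, the first and the last steps which contain a jump are steps $i+1$ and $n-l$, with $i,l<n/4$, and each contains exactly one. Given $i$ and $l$, the operator $S_n$ becomes $f\mapsto\Pi_l\big(\kappa_h*S_m(\kappa_h*\Pi_if)\big)$, where $m:=n-i-l-2$ and $mh\in[1/4,1]$. Put $f_1:=\kappa_h*\Pi_if$ and $f_1^B:=\kappa_h*\Pi_i^Bf^\sharp$, and define $g_1,g_1^B$ likewise with $l$ in place of $i$. Applying Lemma~\ref{L:dom}(c) twice, we bound the conditional deficit by
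\begin{align*}
\int\big(g_1^B\,S_m^Bf_1^B-g_1\,S_mf_1\big)&\geq\iota(g^\sharp)\int\big(S_m^Bf_1^B-S_mf_1\big)\\
&=\iota(g^\sharp)\int\big(f_1^B\,S_m^B1-f_1\,S_m1\big)\geq\iota(g^\sharp)\,\iota(f^\sharp)\int(S_m^B1-S_m1).
\end{align*}
The claim follows from (\ref{iota}) and Proposition~\ref{P:disc}. \qed

\bigskip\noindent{\bf Proof of (\ref{FK}).} We are in the exit case. The operator $\Si$ is symmetric and positivity preserving, and its norm on $L^2$ is $e^{-\lambda(D)}$. Let $f\geq0$ be bounded and vanish outside $D$. By Lemma~\ref{L:weight} and homogeneity,
\begin{equation}\label{e1}
\int f\,\Si f\leq e^{-\lambda(B)}\|f\|_2^2-c\,\A(D)^2\|f\|_1^2.
\end{equation}
Next, $\liminf_{|\xi|\to\infty}\Psi(\xi)>\lambda(B)$. Indeed, by the Riemann--Lebesgue lemma this limit is infinite unless $X$ is a compound Poisson process. In that case it equals the total jump rate, which exceeds $\Ei(1_B)/|B|\geq\lambda(B)$. Since $|\widehat f|\leq\|f\|_1$, there is $\eta>0$ such that
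\begin{equation}\label{e2}
\int f\,\Si f\leq(2\pi)^{-d}\int e^{-\Psi}|\widehat f|^2\leq(e^{-\lambda(B)}-\eta)\|f\|_2^2+C\|f\|_1^2.
\end{equation}
Take the convex combination of (\ref{e1}) and (\ref{e2}) in which $\|f\|_1^2$ cancels. This gives $e^{-\lambda(D)}\leq e^{-\lambda(B)}-c'\A(D)^2$, and hence (\ref{FK}). \qed

\bigskip\noindent{\bf Proof of (\ref{cap}) for $q=0$.} We are in the sausage case. Since $C^0$ is regular and our constants are locally uniform in $v$, we may assume that $D$ is bounded and open. We may also assume that $C^0(D)\leq C^0(B)+1$. We first show that
\begin{equation}\label{halo}
|\{x:\P_x(T_D<\infty)>1/2\}|\leq C.
\end{equation}
The equilibrium potential $e^q(x):=\E_x[e^{-qT_D}]$ is integrable, and $\Ei(e^q)\leq C^q(D)\leq C^0(B)+2$ for small $q>0$. Let $U:=\{e^q>1/2\}$. By Plancherel's theorem and the Cauchy--Schwarz inequality, for every $\eta>0$,
$$
\frac{|U|^2}4\leq\Big(\int_Ue^q\Big)^2\leq C\int\frac{|\widehat{1_U}|^2}{\Psi}\leq C|U|^2\int_{|\xi|<\eta}\frac{{\rm d}\xi}{\Psi(\xi)}+\frac{C|U|}{\inf_{|\xi|\geq\eta}\Psi(\xi)}.
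$$
As $X$ is symmetric and transient, $1/\Psi$ is integrable near $0$ by the Chung--Fuchs criterion \cite[Section 37]{S99}. Choosing $\eta$ small gives $|U|\leq C$, and letting $q\downarrow0$ gives (\ref{halo}).

For $k\geq0$, let $f_k:=\Si^k1_{K^c}$. By (\ref{halo}), applied to $D$ and to $B$, all the functions $f_k^\sharp$ and $f_k^B$ are at least $1/2$ outside a fixed ball. Let $0\leq k<T$ be integers. Apply Lemma~\ref{L:weight} to $f=f_k$ and to all $g$ with $g^\sharp=f_{T-k-1}^B$. By (\ref{res}) and the symmetry of $\Si^B$,
$$
\int\big(f_k^\sharp\,f_{T-k}^B-f_{k+1}^\sharp\,f_{T-k-1}^B\big)\geq c\,\A(D)^2.
$$
The sum over $k$ telescopes to $W_T(D)-W_T(B)\geq cT\A(D)^2$. Since $W_t$ is nondecreasing and subadditive in $t$, it follows that $W_t(D)-W_t(B)\geq c\lfloor t\rfloor\A(D)^2-W_1(B)$ for all $t>0$. Inserting this in (\ref{Cq}) and letting $q\downarrow0$ completes the proof. \qed

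\section{Some Open Questions}\label{S:open}

Our results concern a fixed set and an isotropic process, whereas the comparison in \cite{DSS14} also covers time-dependent sets and arbitrary L\'evy processes. For sets $(D_s)_{s\leq t}$ of equal volume, one may ask whether the deficit is at least a constant times
$$
\inf_{z\in\R^d}\Big(\int_0^t|D_s\,\triangle\,(D_s^*+z)|\dd s\Big)^2.
$$
For moving balls this would be a quantitative Pascal principle. For a general process compared with its rearrangement, balls must be replaced by ellipsoids, because $W_t$ is unchanged when one volume preserving linear map is applied to both $X$ and $D$. Is the deficit then at least quadratic in the distance of $D$ from the ellipsoids, as in Christ's theorem \cite{C17} on the Riesz--Sobolev inequality?

The constants in Section~\ref{S:jump} come from jumps of macroscopic size. We therefore do not cover jump densities with small support. For stable processes, our constants tend to $0$ as $\alpha\uparrow2$, although the inequalities hold at $\alpha=2$. It would be interesting to have one argument which covers both Sections~\ref{S:jump} and \ref{S:BM}.

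\appendix

\section{Properties of Symmetric Domination}\label{S:dom}

In the sausage case, $\succ$ is the order introduced in \cite[Section 2]{DSS14}, and part (b) below is proved there. In the exit case it is the classical comparison of concentrations. We give the short proofs for both cases at once. They rely on two standard facts, which in the sausage case are applied to $1-f$ and $1-\theta$. First, for $f,\theta\in\Ci$ and a symmetric decreasing probability measure $p$, the Hardy--Littlewood and Riesz inequalities \cite[Theorems 3.4 and 3.7]{LL01} give
\begin{equation}\label{riesz}
\int\big(f^\sharp\cdot p*\theta^\sharp-f\cdot p*\theta\big)\geq0.
\end{equation}
Secondly, the Hardy--Littlewood inequality is sharp \cite[Chapter 2, Theorem 2.7]{BSh88}: for $f\in\Ci$ and monotone $\theta_0\in\Ci$,
\begin{equation}\label{res}
\inf\Big\{\int(f^\sharp\theta_0-f\theta):\theta\in\Ci,\ \theta^\sharp=\theta_0\mbox{ a.e.}\Big\}=0.
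\end{equation}

\begin{lem}\label{L:dom}
For every $f\in\Ci$ we have $f^\sharp\succ f$. If $g\succ f$ and $g'\succ f'$, then the following hold.
\begin{enumerate}
\item[\rm(a)] $\int(g-f^\sharp)\theta\geq0$ for every bounded monotone $\theta\geq0$. In particular, $g\succ f^\sharp$ and $\int(g-f)\geq0$.
\item[\rm(b)] $1_{K_B^c}\,g\succ1_{K^c}f$, and $p*g\succ p*f$ for every symmetric decreasing probability measure $p$.
\item[\rm(c)] If $f=0$ on $K$, $g=0$ on $K_B$, and $g'\geq\iota\geq0$ off $K_B$, then $\int(gg'-ff')\geq\iota\int(g-f)$.
\end{enumerate}
\end{lem}

\noindent{\bf Proof.} The first assertion is (\ref{riesz}) with $p$ the unit mass at $0$.

(a) For monotone $\theta\in\Ci$, this follows from (\ref{dom}) and (\ref{res}). The general case follows by decomposing $\theta$ into level sets and using dominated convergence.

(b) Rearrangement preserves order, so $(1_{K^c}\theta)^\sharp\leq1_{K_B^c}\theta^\sharp$. The first claim follows by applying (\ref{dom}) to $1_{K^c}\theta$. For the second, recall that convolution with $p$ preserves monotone functions \cite[Appendix A]{DSS14}. By (\ref{riesz}) and (a),
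$$
\int\big(\theta^\sharp\cdot p*g-\theta\cdot p*f\big)\geq\int(g-f^\sharp)\cdot p*\theta^\sharp\geq0.
$$

(c) Apply (\ref{dom}) for $g'\succ f'$ with $\theta=f$. Since $g$ and $f^\sharp$ vanish on $K_B$, we get
$$
\int(gg'-ff')\geq\int(g-f^\sharp)g'=\iota\int(g-f)+\int(g-f^\sharp)(g'-\iota)_+.
$$
The last integral is nonnegative by (a). \qed

\end{document}
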